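\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
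\newcommand{\eps}{\varepsilon}
\newcommand{\q}{/\!\!/}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Descent for ideals and differential operators on quotients]
{Harish-Chandra descent for ideals, differential operators on quotients
and a question of Levasseur and Stafford}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levasseur and Stafford asked whether the ring of differential operators on
$V\q G$ is simple for every representation $V$ of a complex reductive group
$G$. In Part 1 we adapt the generalized Harish-Chandra descent of Aizenbud
and Gourevitch to two-sided ideals, and prove a homogeneity theorem for
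equivariant modules over the Weyl algebra.

In Part 2 we answer the question affirmatively for all orthogonal
representations of all reductive groups, and for all representations whose
weights dominate the roots. The second class contains all but finitely many
representations of any simple group, up to trivial summands.

As a consequence we obtain simplicity for all rings of matrix invariants,
for character varieties of free groups, for double quotients of a reductive
group by reductive subgroups, and for all representations of $\SL_2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Aizenbud and Gourevitch \cite{AG} prove vanishing of equivariant
distributions on an affine variety in two steps. The Luna Slice Theorem
moves the problem to the null cones of the normal spaces to closed orbits.
On a null cone, a homogeneity argument finishes the proof, provided that a
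numerical inequality holds.

In this paper we carry out these two steps for two-sided ideals in rings of
differential operators. Denote by $\cD(Y)$ the ring of differential operators
on an affine variety $Y$. The following problem was raised in \cite{LS}.

\begin{question*}[Levasseur--Stafford]
Let $V$ be a representation of a complex reductive group $G$. Is the ring
$\cD(V\q G)$ simple?
\end{question*}

\subsection{Main results}
Our first result is Theorem \ref{Orth}. A representation is \emph{orthogonal}
if it has an invariant non-degenerate symmetric bilinear form.

\begin{theorem*}
For every orthogonal representation $V$ of a reductive group $G$, the ring
$\cD(V\q G)$ is simple.
\end{theorem*}

The group need not be connected, and there is no condition on the size of
$V$. Examples are the simultaneous conjugation action of $\GL_n$ on $m$-tuples
of matrices, and $V=U\oplus U^*$ for any representation $U$. By descent, the
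theorem extends to smooth affine varieties with an invariant metric
(Corollary \ref{Metric}).

For a cocharacter $\lambda$ of $G$, let $p_V(\lambda)$ be the sum of the
positive weights of $\lambda$ on $V$. We call $V$ \emph{large} if
$$p_V(\lambda)>p_\g(\lambda)\quad\text{for all non-trivial }\lambda,$$
where $\g$ is the adjoint representation. Our second result is Theorem
\ref{Large}. It is also an ingredient in the proof of the first.

\begin{theorem*}
For every large representation $V$ of a reductive group $G$, the ring
$\cD(V\q G)$ is simple.
\end{theorem*}

A simple group has only finitely many representations that are not large, up
to trivial summands (Corollary \ref{Semisimple}). We deduce the theorem from a
Bernstein inequality for the quantum Hamiltonian reduction of $\cD(V)$
(Theorem \ref{Bernstein}).

We do not answer the question for representations that are neither orthogonal
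nor large. Section \ref{Remaining} describes what is left.

\subsection{Related work}
The analogous question in positive characteristic was settled by Smith and
Van den Bergh \cite{SV}. In characteristic zero the answer was known for
finite groups (see \cite{LS}), for tori (Musson and Van den Bergh \cite{MV}),
for the classical rings of invariants (Levasseur and Stafford \cite{LS}), and
for certain representations of $\SL_2$ (Van den Bergh \cite{V96}). Schwarz
\cite{Sch} proved that for most representations of a semisimple group all
differential operators on $V\q G$ lift to $V$. To our knowledge, the two
theorems above were known only in the listed cases and in cases that reduce to
them, such as smooth quotients.

Our descent follows \cite[\S 3]{AG}. The Homogeneity Theorem \ref{Hom} plays
the role of \cite[\S 5]{AG}, and largeness plays the role of the trace
inequality in \cite[\S 7.3]{AG}.

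The proof of the Homogeneity Theorem combines three known devices. These are
Vogan's cohomological study of lowest $K$-types \cite{Vog}, the
Casselman--Osborne lemma \cite{CO}, and the induction on zonotopes of
\v{S}penko and Van den Bergh \cite{SpV,SpV2} and Halpern-Leistner and Sam
\cite{HLS}. We use as an essential input Van den Bergh's theorem on
Cohen--Macaulay modules of covariants \cite{V91}.

Weight conditions of a similar kind appear in the exactness theorem of McGerty
and Nevins \cite{MN}. The inequality defining largeness is a strict form of
the temperedness criterion of Benoist and Kobayashi, and Proposition
\ref{Crit} is a relative of their theorem on orthogonal modules \cite{BK}.

\subsection{Structure of the paper}
In \S\ref{SecPrel} we fix notation. In \S\ref{SecDesc} we prove the descent
theorem and its inductive version, and in \S\ref{SecHom} the Homogeneity
Theorem.

In \S\ref{SecLarge} we treat large representations, and in \S\ref{SecOrth}
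orthogonal ones. Applications are in \S\ref{SecApp}.

Appendix \ref{AppRing} contains two standard lemmas from ring theory. In
Appendix \ref{AppCov} we prove a duality for modules of covariants, which is
used in \S\ref{SecLarge}.

\part{Descent and homogeneity}

\section{Preliminaries and notation}\label{SecPrel}

\subsection{Conventions}
\begin{itemize}
\item The ground field is $\C$. Reductive groups may be disconnected.
Representations denoted by $V$ are finite-dimensional.
\item Ideals are two-sided. Modules are left modules.
\item For a reductive group $G$ we fix a maximal torus and a Borel subgroup of
$G^\circ$. We denote by $\ft$ the Lie algebra of the torus, by $\ft_\R$ the real
span of its cocharacters, by $\n$ the nilradical of the Borel subalgebra, by
$W$ the Weyl group and by $\rho$ the half-sum of positive roots.
\item If $V$ has weights $\beta_1,\dots,\beta_m$, counted with multiplicity, we
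put
$$p_V(\lambda):=\sum_i\max(\beta_i(\lambda),0),\qquad\lambda\in\ft_\R.$$
Thus $p_{V^*}(\lambda)=p_V(-\lambda)$, and
$p_\g(\pm\lambda)=2\rho(\lambda)$ for dominant $\lambda$.
\item We put $d(G,V):=\dim V-\dim V^G$.
\item A point is \emph{stable} if its orbit is closed and its stabilizer is
finite.
\end{itemize}

\subsection{Luna slices}

\begin{theorem}[\cite{Lun}]\label{Luna}
Let a reductive group $G$ act on a smooth affine variety $X$. Let $x\in X$ have
a closed orbit, and put $N_x:=T_xX/\g x$. Then $G_x$ is reductive, and there
are a locally closed $G_x$-invariant affine subvariety $Z\ni x$ and a
$G_x$-map $Z\to N_x$, $x\mapsto0$, with the following properties.
\begin{enumerate}
\item The maps $Z\to N_x$ and $G\times_{G_x}Z\to X$ are \'etale and preserve
stabilizers. The induced maps $Z\q G_x\to N_x\q G_x$ and $Z\q G_x\to X\q G$ are
\'etale.
\item If $x\in\overline{Gx'}$ then $G_{x'}$ is conjugate to a subgroup of
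$G_x$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Lun,LR}]\label{LR}
Let $V$ be a representation of a reductive group $G$. The stabilizers of closed
orbits in $V$ have a smallest conjugacy class. Let $H=G_x$ belong to it. Then
$N_x\q H=N_x^H$, and restriction gives an isomorphism
$\cO(V)^G\cong\cO(V^H)^{N_G(H)}$.
\end{theorem}

\begin{lemma}\label{Slices}
Let $x\in X$ be as in Theorem \ref{Luna}.
\begin{enumerate}
\item If $T_xX$ is an orthogonal representation of $G_x$ then so is $N_x$.
\item If $X=V$ is a representation and $x\neq0$ then $d(G_x,N_x)<\dim V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A representation is orthogonal if and only if it is self-dual and each
symplectic irreducible occurs in it with even multiplicity. Now use
$N_x\oplus\g\cong T_xX\oplus\g_x$, where $\g$ and $\g_x$ are orthogonal.

(2) Some homogeneous invariant $f$ of positive degree does not vanish at $x$.
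Its differential at $x$ kills $\g x$ but not $x$. So $x$ gives a non-zero fixed
vector in $N_x$.
\end{proof}

\subsection{Differential operators}

\begin{lemma}\label{Basic}
Let $Y$ be an irreducible affine variety.
\begin{enumerate}
\item $\cD(Y)$ is a domain. Its finitely generated subalgebras have
Gelfand--Kirillov dimension at most $2\dim Y$.
\item Every non-zero ideal of $\cD(Y)$ contains a non-zero function.
\item If $\cD(Y)$ is simple then so is $\cD(Y\times\C^k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $\cD(Y)$ embeds in $\cD(Y_0)$ for a smooth affine open subset
$Y_0$. The latter is a domain of Gelfand--Kirillov dimension $2\dim Y$.

(2) A non-zero element of minimal order in the ideal commutes with all
functions, so it is a function.

(3) Take a non-zero function in the ideal. Commutators with the partial
derivatives along $\C^k$ turn it into a non-zero function on $Y$.
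\end{proof}

\section{Descent for two-sided ideals}\label{SecDesc}

\subsection{The descent theorem}

\begin{definition}
Let $Y$ be an irreducible affine variety and $y\in Y$. We say that $\cD(Y)$ is
\textbf{simple at $y$} if for every non-zero $f\in\cO(Y)$ the ideal
$\cD(Y)f\cD(Y)$ contains a function that does not vanish at $y$.
\end{definition}

By Lemma \ref{Basic}(2) and the Nullstellensatz, $\cD(Y)$ is simple if and only
if it is simple at every point.

\begin{theorem}\label{Descent}
Let a reductive group $G$ act on a smooth irreducible affine variety $X$, and
let $x\in X$ have a closed orbit. If $\cD(N_x\q G_x)$ is simple then
$\cD(X\q G)$ is simple at the image of $x$. In particular, if this holds for all
such $x$ then $\cD(X\q G)$ is simple.
\end{theorem}

The proof rests on the following lemma.

\begin{lemma}\label{Etale}
Let $\phi:Y'\to Y$ be an \'etale map of irreducible affine varieties, and let
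$y'\in Y'$. Then $\cD(Y')$ is simple at $y'$ if and only if $\cD(Y)$ is simple at
$\phi(y')$.
\end{lemma}

\begin{proof}
Put $R:=\cO(Y)$ and $R':=\cO(Y')$. Let $P^k_R$ be the algebra of principal
parts, that is, the quotient of $R\otimes R$ by the $(k+1)$-st power of the ideal
of the diagonal. Since $\phi$ is \'etale, $P^k_{R'}=R'\otimes_RP^k_R$. Hence
$\cD(Y')=R'\otimes_R\cD(Y)$, and $\cD(Y)$ is a subring of $\cD(Y')$.

Every non-zero element of $R'$ has a non-zero multiple in $R$. This proves the
``if'' part.

For the converse, let $I$ be an ideal of $\cD(Y)$ and let $\delta\in I$ have order
$k$. The $R'$-bimodule generated by $\delta$ is
$P^k_{R'}\delta=R'P^k_R\delta\subset R'I$. Thus $R'I=R'\otimes_RI$ is an ideal of
$\cD(Y')$. By flatness, $R'I\cap R'=R'(I\cap R)$. If $I\neq0$ and $\cD(Y')$ is
simple at $y'$, then some element of $R'(I\cap R)$ does not vanish at $y'$.
Hence some element of $I\cap R$ does not vanish at $\phi(y')$.
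\end{proof}

\begin{proof}[Proof of Theorem \ref{Descent}]
Let $Z$ be as in Theorem \ref{Luna}, and let $Y'$ be the component of the normal
variety $Z\q G_x$ that contains the image of $x$. Apply the lemma first to
$Y'\to N_x\q G_x$ and then to $Y'\to X\q G$.
\end{proof}

\subsection{An inductive version}
The next statement says that a minimal counterexample is concentrated on the
null cone.

\begin{corollary}\label{Inductive}
Let $V$ be a representation of a reductive group $G$. Suppose that
$\cD(N_x\q G_x)$ is simple for every non-zero $x\in V$ with closed orbit. Then
every non-zero ideal of $\cD(V\q G)$ contains a power of each invariant
polynomial that vanishes at $0$.
\end{corollary}

\begin{proof}
By Theorem \ref{Descent}, the functions in the ideal have no common zero other
than the image of $0$.
\end{proof}

\section{Homogeneity for equivariant modules}\label{SecHom}

In this section $G$ is connected and $V$ is an arbitrary representation.

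\subsection{Preliminaries}
Put $D:=\cD(V)$. Choose a basis of weight vectors in $V$. Then $D$ is generated
by the coordinates $x_i$, of weight $-\beta_i$, and the derivatives $\partial_i$,
of weight $\beta_i$. For $y\in\g$ let $\mu(y)\in D$ be the vector field by which
$y$ acts on $\cO(V)$. For $\lambda\in\ft$ we have
$\mu(\lambda)=-\sum_i\beta_i(\lambda)x_i\partial_i$.

\begin{notation}
Let $\cM$ be the category of $D$-modules $M$ with a rational action of $G$ such
that the multiplication $D\otimes M\to M$ is equivariant. For $y\in\g$ we write
$y$ for the differential of the action of $G$ on $M$, and put
$$\nu(y):=y-\mu(y).$$
\end{notation}

Then $\nu$ is an action of $\g$ that commutes with $D$. Through $\nu$, the center
$\cZ$ of $\cU(\g)$ acts on every object of $\cM$ by endomorphisms, and this action
commutes with all morphisms. Let $\eps:\cZ\to\C$ be the infinitesimal character
of the trivial representation.

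\begin{definition}
We call $M\in\cM$ \textbf{local} if every $z\in\cZ$ with $\eps(z)\neq0$ acts on it
invertibly. For any $M\in\cM$, the localization $M_\eps$ of $M$ at $\ker\eps$ is a
local object of $\cM$.

A \textbf{type} of $M$ is the highest weight of an irreducible
$G$-subrepresentation of $M$. A dominant weight $\sigma$ is \textbf{small} if
$\sigma(\lambda)\le p_V(\lambda)$ for all dominant $\lambda\in\ft_\R$.
\end{definition}

\begin{notation}
For a dominant $\lambda\in\ft_\R$, let $\fa_\lambda\subset D$ be the span of the
$\partial_i$ with $\beta_i(\lambda)>0$ and the $x_i$ with $\beta_i(\lambda)<0$. These
elements commute, and their span is $\n$-invariant. Put
$\fu_\lambda:=\n\ltimes\fa_\lambda$. This Lie algebra acts on every $M\in\cM$, where
$\n$ acts by the differential of the action of $G$.

For a subset $S$ of the above basis of $\fa_\lambda$, denote by $\beta_S$ the sum
of its weights. For the whole basis we write $\beta_{\rm all}$. Note that
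$\beta_{\rm all}(\lambda)=p_V(\lambda)+p_V(-\lambda)$.
\end{notation}

\subsection{The Homogeneity Theorem}

\begin{theorem}\label{Hom}
Every non-zero local module $M\in\cM$ has a small type.
\end{theorem}

We need two lemmas. The first restricts the degrees of homogeneity, with
respect to $\lambda$, of the $\fu_\lambda$-cohomology.

\begin{lemma}\label{Degree}
Let $M\in\cM$ be local and let $\lambda\in\ft_\R$ be dominant. Then $\lambda$ has no
real eigenvalue greater than $-p_V(-\lambda)$ on $H^*(\fu_\lambda,M)$.
\end{lemma}

\begin{proof}
Let $\fl$ be the centralizer of $\lambda$ in $\g$, and let $\n_\lambda\subset\n$ be the
sum of the positive eigenspaces of $\lambda$. Let $\gamma:\cZ\to\cZ(\fl)$ be the
Harish-Chandra homomorphism, so that $z-\gamma(z)\in\cU(\g)\n_\lambda$. We view
$\cZ$ and $\cZ(\fl)$ as algebras of polynomials in the highest weight
$\chi\in\ft^*$. Fix $c>0$ and define $z\in\cZ$ by
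$$z(\chi):=\prod_{w\in W}\Big(c-\big(w(\chi+\rho)-\rho\big)(\lambda)\Big).$$
Since $(w\rho-\rho)(\lambda)\le0$, we have $\eps(z)\neq0$. The factor with $w=1$
shows that $\gamma(z)=z'(c-\lambda)$ for some $z'\in\cZ(\fl)$.

Through $\nu$, the space $M$ is a module over $D\otimes\cU(\g)$. This algebra is
the smash product of $D$ with $\cU(\g)$, where $\g$ is embedded by
$y\mapsto\mu(y)+\nu(y)$. Hence it is free over $\cU(\fu_\lambda)$. So an injective
resolution $J$ of $M$ over $D\otimes\cU(\g)$ is also injective over
$\cU(\fu_\lambda)$. Therefore the complex $J^{\fu_\lambda}$ computes
$H^*(\fu_\lambda,M)$, together with the actions of $\ft$ and $\cZ$.

Let $j\in J^{\fu_\lambda}$. For $y\in\n_\lambda$, the operator $\mu(y)$ is a
combination of products $x_k\partial_i$ of positive $\lambda$-weight. In each of
them the two factors commute, and one lies in $\fa_\lambda$. Hence $\mu(y)j=0$, and
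so $\nu(y)j=0$. It follows that $\nu(z)j=\nu(\gamma(z))j$. It also follows that
$\nu(z')$ preserves $J^{\fu_\lambda}$, because $[\n,z']\subset\cU(\fl)\n_\lambda$.

Next, $x_i\partial_ij=0$ if $\beta_i(\lambda)>0$, and $x_i\partial_ij=-j$ if
$\beta_i(\lambda)<0$. Thus $\mu(\lambda)j=-p_V(-\lambda)j$. Altogether, on
$J^{\fu_\lambda}$ we have
$$\nu(z)=\nu(z')\big(c-p_V(-\lambda)-\lambda\big).$$
So $z$ kills every cohomology class on which $\lambda$ acts by $c-p_V(-\lambda)$.
Since $z$ is invertible on $M$, such a class is zero.
\end{proof}

Fix a $W$-invariant inner product and use it to identify $\ft_\R$ with its dual.
Consider the $W$-invariant polytope
$$\cP:=\sum_i[0,1]\beta_i+\operatorname{conv}(W\rho).$$
The maximum of a dominant $\lambda$ on $\cP$ is $p_V(\lambda)+\rho(\lambda)$. In
particular, a dominant weight $\sigma$ with $\sigma+\rho\in\cP$ is small.

\begin{lemma}\label{Convex}
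Let $\sigma$ be a dominant weight with $\sigma+\rho\notin\cP$. Let $\xi$ be the point
of $\cP$ nearest to $\sigma+\rho$, and put $\lambda:=\sigma+\rho-\xi$. Then
\begin{enumerate}
\item $\lambda$ is dominant and $\sigma(\lambda)>p_V(\lambda)$;
\item $\dist(\sigma+\rho-\beta_S,\cP)<\dist(\sigma+\rho,\cP)$ for every non-empty
subset $S$ of the basis of $\fa_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $h$ be the support function of $\cP$. The maximum of $\lambda$ on $\cP$ is
attained at $\xi$, so $(\sigma+\rho)(\lambda)-h(\lambda)=|\lambda|^2$. For $w\in W$ we
have
$$(\sigma+\rho)(w\lambda)-h(w\lambda)\le(\sigma+\rho-\xi)(w\lambda)\le|\lambda|^2.$$
Since $h$ is invariant, $(\sigma+\rho)(w\lambda)\le(\sigma+\rho)(\lambda)$. As
$\sigma+\rho$ is strictly dominant, $\lambda$ is dominant. Hence
$\sigma(\lambda)-p_V(\lambda)=|\lambda|^2>0$.

(2) Write $\xi=\sum t_i\beta_i+r$ with $0\le t_i\le1$ and
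$r\in\operatorname{conv}(W\rho)$. Since $\xi$ maximizes $\lambda$, we have $t_i=1$ if
$\beta_i(\lambda)>0$ and $t_i=0$ if $\beta_i(\lambda)<0$. Subtracting $\beta_S$ switches
some of these $t_i$ between $0$ and $1$. Thus $\xi-\beta_S\in\cP$, and its distance
from $\sigma+\rho-\beta_S$ is $|\lambda|$. If it were the nearest point of $\cP$, it
would maximize $\lambda$. This is impossible, since $\beta_S(\lambda)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hom}]
Suppose that $M$ has no small type. Choose a type $\sigma$ for which
$\dist(\sigma+\rho,\cP)$ is minimal, and let $\lambda$ be as in Lemma \ref{Convex}.
We compute $H^*(\fu_\lambda,M)$ in the weight $\kappa:=\sigma-\beta_{\rm all}$.

Filter the cochain complex of $\fu_\lambda$ by the degree in $\fa_\lambda^*$. Refine
this filtration using full flags in the spaces $\Lambda^k\fa_\lambda^*$ that are
invariant under the Borel subgroup. The graded pieces are the cochain complexes
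of $\n$ with coefficients in $M$, twisted by the weights
$\beta_S-\beta_{\rm all}$. Here $S$ runs over all subsets of the basis of
$\fa_\lambda$. In the weight $\kappa$, the piece indexed by $S$ has cohomology
$H^*(\n,M)_{\sigma-\beta_S}$.

By Kostant's theorem \cite{Kos}, this space vanishes unless $M$ has a type
$\sigma'$ with $\sigma+\rho-\beta_S\in W(\sigma'+\rho)$. For $S\neq\emptyset$ this
contradicts Lemma \ref{Convex}(2) and the choice of $\sigma$. For $S=\emptyset$ we
get the space of highest weight vectors of weight $\sigma$ in $M$, which is
non-zero. Hence $H^*(\fu_\lambda,M)_\kappa\neq0$.

However, by Lemma \ref{Convex}(1),
$$\kappa(\lambda)=\sigma(\lambda)-p_V(\lambda)-p_V(-\lambda)>-p_V(-\lambda).$$
This contradicts Lemma \ref{Degree}.
\end{proof}

\part{Simplicity}

\section{Large representations}\label{SecLarge}

\subsection{Definition and first properties}

\begin{definition}
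A representation $V$ of a reductive group $G$ is \textbf{large} if
$p_V(\lambda)>p_\g(\lambda)$ for all non-zero $\lambda\in\ft_\R$.
\end{definition}

Both sides are piecewise linear on a rational fan, so it suffices to test
cocharacters. Largeness depends only on $G^\circ$. If $V$ is large then so is
$V^*$, and $V\oplus V^*$ is a large representation of $G\times G$.

\begin{lemma}\label{Stable}
A large representation $V$ has a stable point. In particular,
$\dim V\q G=\dim V-\dim G$.
\end{lemma}

\begin{proof}
We may assume that $G$ is connected. Suppose that there is no stable point. By
the Hilbert--Mumford criterion, $V$ is the union of the sets $GV_{\ge0}$, where
the grading is defined by a non-trivial cocharacter $\lambda$ of the maximal
torus. There are finitely many such sets, so one of them is dense. By generic
smoothness, $\g v+V_{\ge0}=V$ for some $v\in V_{\ge0}$.

For $k\ge1$ we have $\g_{>-k}v\subset V_{>-k}$. Hence $\g/\g_{>-k}$ maps onto
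$V/V_{>-k}$. Summing the dimensions over $k$ gives
$p_V(-\lambda)\le p_\g(-\lambda)$, a contradiction.
\end{proof}

\subsection{The Bernstein inequality}
In this subsection $G$ is connected and $V$ is large. We keep the notation of
\S\ref{SecHom} and put $A:=D^G$. The Bernstein filtration, in which $x_i$ and
$\partial_i$ have degree one, gives $\gr A=\cO(V\oplus V^*)^G$. For a finitely
generated $A$-module $L$, let $\dim L$ be the dimension of the support of $\gr L$
for a good filtration.

\begin{theorem}\label{Bernstein}
Let $L$ be a non-zero finitely generated $A$-module annihilated by
$(D\mu(\g))^G$. Then $\dim L\ge\dim V-\dim G$.
\end{theorem}

For a dominant weight $\sigma$, let $D_\sigma$ be the isotypic component of $D$, and
let $\sigma^*$ be the highest weight of the dual representation. Let
$a\mapsto a^\natural$ be the invariant projection $D\to A$. The following
proposition is proved in Appendix \ref{AppCov}.

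\begin{proposition}\label{Duality}
\leavevmode
\begin{enumerate}
\item $\gr A$ is a Gorenstein domain of dimension $2\dim V-\dim G$.
\item Let $\sigma$ be small. Then $\Ext^i_A(D_{\sigma^*},A)=0$ for $i>0$, and the
pairing $(a,b)\mapsto(ab)^\natural$ gives an isomorphism
$D_\sigma\cong\Hom_A(D_{\sigma^*},A)$.
\end{enumerate}
\end{proposition}

We combine it with the Homogeneity Theorem to obtain a comparison of
extension groups.

\begin{proposition}\label{Compare}
Let $M\in\cM$ be finitely generated, with $\nu(\g)M=0$. Then for all $i$
$$\Ext^i_A(M^G,A)\cong\Ext^i_D(M,D)^G.$$
\end{proposition}

\begin{proof}
Step 1. Construction of a complex $\cE$.\\
For an $A$-module $L$, let
$$\Gamma(L):=\bigoplus_\sigma\Hom_A(D_\sigma,L)$$
be the space of $G$-finite vectors in $\Hom_A(D,L)$. With the action
$(b\phi)(a):=\phi(ab)$ of $D$, it is an object of $\cM$. The functor $\Gamma$ is right
adjoint to the exact functor $M\mapsto M^G$, so it preserves injective objects.

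Choose an injective resolution $A\to I$. Let $\cE$ be the cone of the composition
$D\to\Gamma(A)\to\Gamma(I)$, where the first map sends $b$ to
$a\mapsto(ab)^\natural$. It is a bounded below complex in $\cM$. We obtain an exact
triangle
\begin{equation}\label{Triangle}
\RHom_\cM(M,D)\to\RHom_A(M^G,A)\to\RHom_\cM(M,\cE).
\end{equation}

Step 2. For every cohomology module $F$ of $\cE$ we have $F_\eps=0$.\\
The $\sigma$-isotypic component of $\cE$ is the cone of
$D_\sigma\to\Hom_A(D_{\sigma^*},I)$. By Proposition \ref{Duality}(2), it is acyclic
for small $\sigma$. Hence $F$ has no small types, and neither does $F_\eps$. By
Theorem \ref{Hom}, $F_\eps=0$.

Step 3. End of the proof.\\
The module $M$ has a resolution by projective objects $D\otimes V_k$, where the
$V_k$ are finite-dimensional representations of $G$. So $\Ext^*_\cM(M,F)$ is the
cohomology of a complex with terms $\Hom_G(V_k,F)$, and it commutes with the
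localization of $F$. The actions of $\cZ$ on $\Ext^*_\cM(M,F)$ through $M$ and
through $F$ agree, and $\cZ$ acts on $M$ by $\eps$. Therefore
$$\Ext^*_\cM(M,F)=\Ext^*_\cM(M,F)_\eps=\Ext^*_\cM(M,F_\eps)=0.$$
As $\cE$ is bounded below, the third term of \eqref{Triangle} vanishes. Finally,
the same resolution shows that $\Ext^i_\cM(M,D)=\Ext^i_D(M,D)^G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bernstein}]
The algebra $A$ commutes with $\mu(\g)$, so we can form
$$M:=(D/D\mu(\g))\otimes_AL.$$
This is a finitely generated object of $\cM$ with $M^G=L$. On $D$ we have
$\nu(y)b=-b\mu(y)$, so $\nu(\g)M=0$. The Weyl algebra $D$ has global dimension
$\dim V$. By Proposition \ref{Compare}, $\Ext^i_A(L,A)=0$ for $i>\dim V$.

On the other hand, by Proposition \ref{Duality}(1) and Lemma \ref{Filtered}(1),
this group is non-zero for $i=2\dim V-\dim G-\dim L$. The inequality follows.
\end{proof}

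\subsection{Simplicity for large representations}

\begin{theorem}\label{Large}
Let $V$ be a large representation of a reductive group $G$. Then $\cD(V\q G)$ is
simple.
\end{theorem}

\begin{proof}
Step 1. If $G$ is connected then the image $\bar A$ of $A$ in $\cD(V\q G)$ is
simple.\\
Put $n:=\dim V-\dim G$. Suppose that $\bar A$ has a non-zero proper ideal, and let
$B$ be the quotient. By Lemmas \ref{Basic}(1) and \ref{Stable}, $\bar A$ is a
finitely generated domain with $\GK\bar A\le2n$. A proper quotient of a domain has
Gelfand--Kirillov dimension smaller by at least one
\cite[Proposition 3.15]{KL}. Thus $\GK B\le2n-1$.

Let $x_i^*$ and $\partial_i^*$ be the dual coordinates and derivatives on $V^*$. The
assignment $x_i\mapsto\partial_i^*$, $\partial_i\mapsto x_i^*$ defines an equivariant
anti-isomorphism $\cD(V)\to\cD(V^*)$. It takes $\mu_V(y)$ to $-\mu_{V^*}(y)$. Hence
the bimodule $B$ is a cyclic module over
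$$A\otimes A^{\rm op}=\cD(V\oplus V^*)^{G\times G}.$$

Both $(D\mu(\g))^G$ and $(\mu(\g)D)^G$ act by zero on $\cO(V)^G$. For the second of
them this holds because $\cO(V)^G\cap\g\cO(V)=0$. So $B$ satisfies the hypothesis
of Theorem \ref{Bernstein} for the large representation $V\oplus V^*$ of
$G\times G$. The filtration of $B$ induced from $A$ is good over
$A\otimes A^{\rm op}$. We conclude that $\GK B=\dim B\ge2n$, a contradiction.

Step 2. The general case.\\
Let $\bar A$ be the simple domain attached to $G^\circ$ in Step 1. The finite group
$G/G^\circ$ acts on it, and the ring of invariants $A_1$ is simple by Lemma
\ref{Finite}. There is a ring homomorphism $A_1\to\cD(V\q G)$ which is the
identity on $\cO(V)^G$. By Lemma \ref{Basic}(2), a non-zero ideal of
$\cD(V\q G)$ has a non-zero preimage in $A_1$. Hence it contains $1$.
\end{proof}

\section{Orthogonal representations}\label{SecOrth}

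\subsection{The theorem}

\begin{theorem}\label{Orth}
Let $V$ be an orthogonal representation of a reductive group $G$. Then
$\cD(V\q G)$ is simple.
\end{theorem}

\begin{notation}
We denote by $q$ an invariant non-degenerate quadratic form on $V$. We denote by
$V_{\inf}$ the closed cone of points of $V$ with infinite stabilizer.
\end{notation}

The proof depends on the codimension of $V_{\inf}$. We first treat codimension
at least two, and then codimension one.

\subsection{A criterion for largeness}

\begin{proposition}\label{Crit}
Let $V$ be an orthogonal representation of $G$. If $V_{\inf}$ is empty or has
codimension at least $2$, then $V$ is large.
\end{proposition}

\begin{proof}
We may assume that $G$ is connected and non-trivial, and that $V^G=0$. We argue
by induction on $d(G,V)=\dim V$. The kernel of the action is finite, so the
weights of $V$ span $\ft^*$. Thus the hyperplanes $\beta_i=0$ cut $\ft_\R$ into
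pointed rational cones.

On each of these cones $p_V$ is linear, while $p_\g$ is convex. So
$p_V-p_\g$ is concave and homogeneous there. If $V$ is not large, it follows that
$p_V(\lambda)\le p_\g(\lambda)$ for a cocharacter $\lambda$ that spans an extremal ray
of one of the cones. Let $V^\lambda$ be the fixed space of $\lambda$.

Case 1. $V^\lambda\neq0$.\\
The form $q$ is non-degenerate on $V^\lambda$. Choose $x'\in V^\lambda$ with
$q(x')\neq0$, and a point $x\in\overline{Gx'}$ with closed orbit. Then $x\neq0$.
By Theorem \ref{Luna}(2), after conjugation $\lambda$ takes values in $H:=G_x$.
Since $V\oplus\h\cong N_x\oplus\g$ as representations of $H$, we have
$$p_{N_x}(\lambda)-p_\h(\lambda)=p_V(\lambda)-p_\g(\lambda)\le0.$$
So $N_x$ is not large.

By Theorem \ref{Luna}(1), the set $(N_x)_{\inf}$ has codimension at least $2$
near $0$. As it is a cone, this holds everywhere. By Lemma \ref{Slices}, $N_x$
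is orthogonal and $d(H^\circ,N_x)<\dim V$. This contradicts the induction
hypothesis.

Case 2. $V^\lambda=0$.\\
In rank at least two, every extremal ray lies on one of the hyperplanes
$\beta_i=0$. So $G$ has rank one. If $G$ is a torus then
$p_\g(\lambda)=0<p_V(\lambda)$, because the weights of $V$ are symmetric.

Otherwise we may assume that $G=\SL_2$ and that $\lambda$ is the coroot, so that
$p_\g(\lambda)=2$. The irreducible summands of $V$ have no zero weight. Hence they
are symplectic and occur with even multiplicities. The inequality
$p_V(\lambda)\le2$ then forces $V=\C^2\oplus\C^2$. But in this representation
$V_{\inf}$ is the hypersurface of linearly dependent pairs, contrary to the
assumption.
\end{proof}

\subsection{A derivation of negative degree}

\begin{proposition}\label{Derivation}
Let $V$ be an orthogonal representation of $G$ in which $V_{\inf}$ has codimension
one. Then no proper ideal of $\cD(V\q G)$ contains a power of $q$.
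\end{proposition}

\begin{proof}
Choose coordinates with $q=\sum x_i^2$. Let $f$ be a reduced equation of the union
of the components of $V_{\inf}$ of codimension one. It is a homogeneous
semi-invariant, of degree $k\ge1$.

Let $\phi\in\cO(V)^G$. The gradient field $\nabla\phi$ commutes with the vector
fields $\mu(y)$, $y\in\g$. The set $V_{\inf}$ is the locus where a basis of $\g$
gives linearly dependent vector fields. Hence the local flow of $\nabla\phi$
preserves $V_{\inf}$, and therefore also the hypersurface $f=0$. Thus $f$ divides
$(\nabla\phi)(f)$, and
$$\delta(\phi):=\frac1f\sum_i\frac{\partial f}{\partial x_i}\frac{\partial\phi}{\partial x_i}$$
is a polynomial. It is invariant, since the numerator and the denominator
transform by the same character. So $\delta$ is a derivation of $\cO(V)^G$.

By Euler's identity, $\delta(q)=2k$. An ideal that contains $q^r$ therefore
contains $(\operatorname{ad}\delta)^r(q^r)=r!\,(2k)^r$.
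\end{proof}

\subsection{Proof of Theorem \ref{Orth}}
We argue by induction on $d(G,V)$. We may assume that $G\subset\GL(V)$ and, by
Lemma \ref{Basic}(3), that $V^G=0$. Let $H=G_x$ be as in Theorem \ref{LR}.

If $H\neq1$ then $V^H$ is an orthogonal representation of the reductive group
$N_G(H)$. It has smaller dimension and the same quotient, so we are done by
induction.

If $H=1$ then $V_{\inf}\neq V$. If $V_{\inf}$ is empty or has codimension at least
$2$, apply Proposition \ref{Crit} and Theorem \ref{Large}.

In the remaining case $V_{\inf}$ has codimension one. By Lemma \ref{Slices} and
the induction hypothesis, Corollary \ref{Inductive} applies to $V$. Hence every
non-zero ideal of $\cD(V\q G)$ contains a power of $q$. By Proposition
\ref{Derivation}, it is the whole ring. \qed

\section{Applications}\label{SecApp}

\subsection{Varieties with an invariant metric}

\begin{corollary}\label{Metric}
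Let a reductive group $G$ act on a smooth irreducible affine variety $X$.
Suppose that the tangent bundle of $X$ has an invariant non-degenerate symmetric
bilinear form. Then $\cD(X\q G)$ is simple.
\end{corollary}

\begin{proof}
Combine Lemma \ref{Slices}(1), Theorem \ref{Orth} and Theorem \ref{Descent}.
\end{proof}

\begin{corollary}
Let $G$ be a connected reductive group and $m\ge1$. The rings of differential
operators on the following varieties are simple:
\begin{enumerate}
\item $\g^m\q G$, and in particular the variety of invariants of $m$ matrices of
size $n\times n$;
\item the character variety $G^m\q G$ of a free group;
\item $G\q(H_1\times H_2)$, where $H_1$ and $H_2$ are reductive subgroups acting by
left and right translations.
\end{enumerate}
\end{corollary}

\begin{proof}
An invariant non-degenerate symmetric form on $\g$ defines a bi-invariant metric
on $G$.
\end{proof}

\subsection{Semisimple groups}

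\begin{corollary}\label{Semisimple}
Let $G$ be connected and semisimple. There is a constant $C$ with the following
property. If $d(G,V)>C$ and every non-trivial irreducible summand of $V$ has
finite kernel, then $V$ is large and $\cD(V\q G)$ is simple.

In particular, for a simple group the question of Levasseur and Stafford has a
positive answer for all but finitely many representations, up to trivial
summands.
\end{corollary}

\begin{proof}
On non-trivial irreducible representations of a simple factor of $\g$, the
eigenvalues of its Casimir element are bounded below by a positive constant.
Hence $\sum\beta_i(\lambda)^2\ge c\,d(G,V)|\lambda|^2$, where $c>0$ depends only on
$G$. Since $\sum\beta_i=0$, we get
$$2p_V(\lambda)=\sum|\beta_i(\lambda)|\ge\sqrt{c\,d(G,V)}\,|\lambda|.$$
For large $d(G,V)$ this exceeds $2p_\g(\lambda)$. Now apply Theorem \ref{Large}.
\end{proof}

\begin{corollary}
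The ring $\cD(V\q\SL_2)$ is simple for every representation $V$ of $\SL_2$.
\end{corollary}

\begin{proof}
Up to trivial summands, the representations that are not large are $0$, $\C^2$,
$\C^2\oplus\C^2$ and $\mathfrak{sl}_2$. Their quotients are affine spaces.
\end{proof}

\subsection{The remaining cases}\label{Remaining}
Suppose that the question has a negative answer, and take a counterexample with
$V^G=0$ and $\dim V$ minimal. By our results it is neither orthogonal nor large.
By Corollary \ref{Inductive}, every non-zero ideal contains a power of each
invariant that vanishes at $0$. We do not know how to exclude such ideals in
general.

\begin{remark}
The method of \S\ref{SecLarge} stops exactly at the boundary of largeness. For
$\SL_2$ acting on $\C^2\oplus\C^2$ we have $p_V=p_\g$. Here $\bar A$ is the algebra
of operators on $\C[t]$ generated by $t$ and $t\partial_t^2+2\partial_t$. This is the
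quotient of $\cU(\mathfrak{sl}_2)$ with trivial infinitesimal character, and it
is not simple. The derivation of Proposition \ref{Derivation} is a multiple of
$\partial_t$, which does not lie in $\bar A$.
\end{remark}

\part{Appendices}
\appendix

\section{Two lemmas from ring theory}\label{AppRing}

\subsection{Filtered algebras}

\begin{lemma}\label{Filtered}
Let $A$ be a non-negatively filtered algebra such that $\gr A$ is a finitely
generated commutative Gorenstein domain of dimension $e$. Let $L$ be a non-zero
$A$-module with a good filtration.
\begin{enumerate}
\item $\Ext_A^{e-\dim L}(L,A)\neq0$.
\item If $\gr L$ is a Cohen--Macaulay module of dimension $e$, then
$\Ext^i_A(L,A)=0$ for $i>0$, and $\gr\Hom_A(L,A)=\Hom_{\gr A}(\gr L,\gr A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift a graded free resolution of $\gr L$ to a filtered free resolution of $L$.
This gives a convergent spectral sequence of finitely generated
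$\gr A$-modules, from $E^i:=\Ext^i_{\gr A}(\gr L,\gr A)$ to $\gr\Ext^i_A(L,A)$. Its
differentials raise $i$ by one.

Put $j:=e-\dim L$. As $\gr A$ is Gorenstein, $E^i=0$ for $i<j$, the support of
$E^j$ has dimension $\dim L$, and the support of $E^i$ has smaller dimension for
$i>j$. So $E^j$ cannot be cancelled, which proves (1). In case (2) we have
$E^i=0$ for $i>0$, and the spectral sequence degenerates.
\end{proof}

\subsection{Finite groups}
The next lemma is a form of Maschke's theorem, cf.\ \cite{Mon}.

\begin{lemma}\label{Finite}
Let a finite group $\Pi$ act on a $\C$-algebra $B$ which is a simple domain. Then
$B^\Pi$ is simple.
\end{lemma}

\begin{proof}
The skew group ring $C:=\bigoplus_{\pi\in\Pi}B\pi$ is a finite direct sum of simple
$B$-bimodules. So every ideal $J$ of $C$ is the image of a projection of
$B$-bimodules. Averaging over $\Pi\times\Pi$ gives a projection of $C$-bimodules.
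Hence $J$ is generated by a central idempotent.

Let $e$ be the average of the elements of $\Pi$. Every ideal of $B^\Pi\cong eCe$
has the form $eJe$, so it is generated by a central idempotent as well. Since
$B^\Pi$ is a domain, it is simple.
\end{proof}

\section{Duality for modules of covariants}\label{AppCov}

\subsection{Van den Bergh's theorem}

\begin{theorem}[{\cite{V91}, see also \cite[\S 4.4]{SpV}}]\label{VdB}
Let $E$ be a self-dual representation of a connected reductive group $G$ that has
a stable point. Let $\sigma$ be a dominant weight such that
$$(\sigma+2\rho)(\lambda)<p_E(\lambda)\quad\text{for all non-zero dominant }\lambda.$$
Then the isotypic components $\cO(E)_\sigma$ and $\cO(E)_{\sigma^*}$ are
Cohen--Macaulay modules over $\cO(E)^G$, or zero.
\end{theorem}

In the cited papers the hypothesis is that $\sigma$ is \emph{strongly critical}.
This means that $\sigma+2\rho\in\sum_j(-1,0]\gamma_j$, where the $\gamma_j$ are the
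weights of $E$. For self-dual $E$ this set is the interior of the polytope with
support function $p_E$, so the two formulations agree. The hypothesis is
invariant under $\sigma\mapsto\sigma^*$.

\subsection{Proof of Proposition \ref{Duality}}
Let $G$ be connected and $V$ be large. Put $E:=V\oplus V^*$, $S:=\cO(E)=\gr D$ and
$Y:=E\q G$. Let $\pi:E\to Y$ be the quotient map.

\smallskip
Step 1. The stable locus.\\
By Lemma \ref{Stable}, both $V$ and $V^*$ have stable points. A pair is stable as
soon as one of its components is stable. Hence the set $E^s$ of stable points
has complement of codimension at least $2$, and $\dim Y=2\dim V-\dim G$.

The set $E^s$ is the preimage of an open subset $Y^s\subset Y$. The variety $Y$ is
normal, and the preimage of a divisor in its smooth locus is a divisor. So
$Y\setminus Y^s$ has codimension at least $2$.

\smallskip
Step 2. The free locus.\\
The group $G$ acts with determinant one on $E$ and on $\g$. So for $x\in E^s$ the
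finite group $G_x$ acts on $N_x$ with determinant one, and its image contains no
reflections. By Theorem \ref{Luna}, near $\pi(x)$ the variety $Y$ is isomorphic to
$N_x/G_x$ in the \'etale topology.

Consequently there is an open subset $Y_0\subset Y^s$, with complement of
codimension at least $2$ in $Y$, over which the stabilizers act trivially on the
slices. Over $Y_0$ the map $\pi$ is \'etale locally a projection
$G/H\times Y_0\to Y_0$, with $H$ finite.

\smallskip
Step 3. Proof of (1).\\
Contract the volume form of $E$ with the vector fields given by a basis of $\g$.
The result is an invariant horizontal form, and it descends to a nowhere
vanishing top form on $Y_0$. Hence the canonical module of $Y$ is trivial; this
is a special case of \cite{Kno}. By the theorem of Hochster and Roberts
\cite{HR}, $Y$ is Cohen--Macaulay. So it is Gorenstein.

\smallskip
Step 4. Proof of (2).\\
Let $\sigma$ be small and let $\lambda\neq0$ be dominant. By largeness,
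$$(\sigma+2\rho)(\lambda)\le p_V(\lambda)+p_\g(-\lambda)<p_V(\lambda)+p_V(-\lambda)=p_E(\lambda).$$
By Theorem \ref{VdB}, the torsion-free $S^G$-modules $S_\sigma$ and $S_{\sigma^*}$ are
maximal Cohen--Macaulay or zero. In particular they are reflexive.

Consider the map
$$S_\sigma\to\Hom_{S^G}(S_{\sigma^*},S^G)$$
given by multiplication followed by the invariant projection. Over $Y_0$ both
sides are vector bundles. On the fibers the map is the pairing between
$\cO(G/H)_\sigma$ and $\cO(G/H)_{\sigma^*}$, which is perfect. So the map is an
isomorphism over $Y_0$, and by reflexivity it is an isomorphism.

Finally, $\gr D_{\sigma^*}=S_{\sigma^*}$. Lemma \ref{Filtered}(2) gives the vanishing
of the higher extension groups. It also shows that the filtered map
$D_\sigma\to\Hom_A(D_{\sigma^*},A)$ induces the above isomorphism on associated
graded spaces. The filtrations are exhaustive and bounded below, so this map is
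an isomorphism. \qed

\end{document}
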